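# THE MONADIC THEORY OF CHAINS OF POWER ℵ₁ MAY BE DECIDABLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah conjectured in 1975 that the monadic second-order theory of the linear orders of power at most ℵ₁ is decidable whenever the continuum hypothesis fails. We prove that this theory is decidable under the Proper Forcing Axiom, and that it is undecidable in a generic extension where $2^{\aleph_0}=\aleph_2$. The conjecture is therefore independent of ZFC, provided PFA is consistent.

## 0. Introduction

The *monadic theory* of a class of chains (linear orders) consists of the sentences true in all its members, where quantifiers range over points and over arbitrary sets of points. A chain is *σ-scattered* if it is a countable union of subchains, none of which contains a copy of the rationals.

The monadic theory is decidable for the countable chains [Ra], for ω₁ [Bu], and for the σ-scattered chains of power at most ℵ₁ [Sh]. It is undecidable for the real line ([Sh] from CH, [GuSh1] in ZFC). For ω₂ the answer depends on the set theory [GMS]. Lifsches and Shelah [LiSh] proved that, consistently, no chain interprets Peano arithmetic, although arithmetic is always reducible to the monadic theory of order.

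One may ask how large the chains must be before even a reduction is possible. In the introduction of [Sh], Shelah conjectured:

(∗) *If $\aleph_1<2^{\aleph_0}$, the monadic theory of the chains of power at most ℵ₁ is decidable.*

The hypothesis is necessary, because of the real line. Short chains, those embedding neither ω₁ nor its reverse, were analysed in [Sh] and [GuSh2], where many uncountable ones are shown to behave like countable chains. As far as we know, (∗) has remained open. We prove:

**Theorem A.** *Assume PFA. Every monadic sentence that holds in a chain of power at most ℵ₁ holds in a σ-scattered chain of power at most ℵ₁. Hence the monadic theory of the chains of power at most ℵ₁ is decidable.*

**Theorem B.** *Assume GCH. There is a cardinal-preserving generic extension in which $2^{\aleph_0}=\aleph_2$ and the monadic theory of the chains of power at most ℵ₁ is undecidable.*

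PFA implies $2^{\aleph_0}=\aleph_2$ (see [Je]). So under PFA undecidability begins exactly at the continuum.

In §1 we recall partial theories and the results we quote. In §2 we attach to each point of a dense chain a *germ*, which describes the ω₁-sequences converging to it, the ω₁-sequences converging to their points, and so on. In §3 and §4 we copy colourings and convex partitions from one chain to another with the same germs. Theorem A follows in §5.

The copying uses two facts supplied by PFA. A chain of power ℵ₁ has only ℵ₁ cuts of uncountable cofinality, and no ℵ₁ infinite sets guess the clubs of ω₁. For Theorem B we violate the first fact. In §6 we add a Kurepa tree whose branches carry hidden clubs, and in §7 we use the cuts given by these branches to reduce arithmetic.

The composition method is that of [Sh]. Avoiding a small set by means of continuum many disjoint choices is an idea of [Sh] and [GuSh2]. The forcing combines the usual one for a Kurepa tree with the club shooting of [BHK]. Coding by reflection of stationary sets goes back to [GMS], and reductions through forcing with intervals to [Sh] and [GuSh3].

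## 1. Partial theories

**Definition 1.1.** A *word* over a finite alphabet Σ is a nonempty chain with a map $X$ into Σ. An *$r$-lift* of $X$ is a word over $\Sigma\times r$ on the same chain whose first coordinate is $X$. For a finite sequence $\bar k$ of positive integers define $Th_{\bar k}(X)$ as follows.

- $Th_\emptyset(X)$ consists of the set of letters of $X$ and the set of pairs $(X(x),X(y))$ with $x<y$.
- $Th_{r^\frown\bar k}(X)=\{Th_{\bar k}(Y): Y\text{ is an }r\text{-lift of }X\}$.

For fixed Σ and $\bar k$ there are finitely many values, each defined by a monadic sentence. Every monadic sentence is decided by a suitable $Th_{\bar k}$.

**Theorem 1.2 (composition; [Sh], §2).** *Given Σ and $\bar k$, there is $\bar l$ of the same length as $\bar k$ such that $Th_{\bar k}(\sum_{i\in I}X_i)$ is determined by $Th_{\bar l}$ of the word $i\mapsto Th_{\bar k}(X_i)$.*

**Proof.** Induct on the length; length 0 is clear. A lift $Y$ of the sum gives the lift $i\mapsto(Th_{r^\frown\bar k}(X_i),Th_{\bar k}(Y_i))$ of the index word. Copy this lift to a sufficiently equivalent index word. The copy has the same letters, so each second coordinate belongs to the first and is realized by a lift of the summand. Now apply the induction hypothesis. ∎

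For a structure $M$ in a finite relational language, its *$n$-type* $Tp_n(M)$ is the set of monadic sentences of quantifier depth at most $n$ true in $M$. We use the following standard facts.

**Fact 1.3.**

1. Given $n,r$, there is $m$ such that, if $Tp_m(M)=Tp_m(M')$, every $r$-colouring of $M$ has the same $n$-type as some $r$-colouring of $M'$.
2. The $n$-type of a disjoint union is determined by the number of summands of each $n$-type, all infinite numbers being counted as equal.
3. The $n$-type of two rooted trees joined at their roots is determined by their $n$-types.

Let $M^\sharp$ be the set of finite sequences from $M$, with the initial segment relation and with a copy of the relations of $M$ on the immediate successors of each sequence.

**Theorem 1.4 (Shelah–Stup; see [Sh], [Wa]).** *For every monadic sentence φ there is a monadic sentence φ′ such that, for all $M$, $M^\sharp\models\varphi$ if and only if $M\models\varphi'$.*

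**Theorem 1.5 ([Sh], Introduction, together with [Bu]).** *The monadic theory of the σ-scattered chains of power at most ℵ₁ is decidable.*

## 2. Lines and trees

**Context.** In §§2–5 we assume two consequences of PFA, both in [Ba].

(H1) Every tree of height ω₁ and power ℵ₁ has at most ℵ₁ uncountable branches.

(H2) For every family of at most ℵ₁ infinite subsets of ω₁, some club of ω₁ includes none of them.

Note that (H2) implies $\aleph_1<2^{\aleph_0}$.

**Lemma 2.1.** *A chain $C$ of power at most ℵ₁ has at most ℵ₁ initial segments of uncountable cofinality. The same holds for final segments of uncountable coinitiality.*

**Proof.** Write $C$ as an increasing union of countable sets $C_\alpha$, $\alpha<\omega_1$. The pairs $(\alpha,\{x\in C_\alpha:x\le c\})$, for $c\in C$, form a tree of power at most ℵ₁ under restriction. An initial segment $L$ of uncountable cofinality gives the branch $\langle(\alpha,L\cap C_\alpha):\alpha<\omega_1\rangle$, and this branch determines $L$. Apply (H1). ∎

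**Definition 2.2.** A *line* over Σ is a dense, Dedekind complete chain without endpoints, of countable cofinality and coinitiality, in which some points are *marked* by letters of Σ and the others are *blank*. We require that:

- the marked points are dense, and there are at most ℵ₁ of them;
- every blank point has countable cofinality on both sides.

The partial theories and lifts of a line, or of an interval in it, are those of the word formed by its marked points. An open interval is *tame* if it is itself a line, that is, if its cofinality and coinitiality are countable.

Every interval has at least $2^{\aleph_0}$ points, so the blank points are dense. Hence every tame interval can be cut into tame intervals by a ℤ-sequence of blank points converging to its ends.

**Definition 2.3.**

1. A *left fan* of $x$ is an increasing continuous ω₁-sequence converging to $x$, all of whose points have left cofinality ω. Right fans are defined symmetrically. A point has a fan on a side exactly when that side has uncountable cofinality.
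2. A *tree at $x$* is obtained by choosing a fan on each uncountable side of $x$, doing the same at every point of these fans, and so on. As a structure, its nodes are the finite paths from $x$. It carries the letters, the left-child and right-child relations, and the order of each fan.
3. A *thinning* of a tree replaces the fans by club subsets, discarding the descendants of the removed nodes.
4. The *germ* $g_n(x)$ is the set of $n$-types $t$ such that every tree at $x$ has a thinning of type $t$.

Any two trees at $x$ have a common thinning. We always take $n$ large enough for $g_n(x)$ to show the letter of $x$ and its uncountable sides.

**Lemma 2.4.**

1. *Every tree at $x$ has a thinning all of whose thinnings have their $n$-type in $g_n(x)$. Thus $g_n(x)\ne\emptyset$, and $g_m(x)$ determines $g_n(x)$ for $m\ge n$.*
2. *For each value θ, the statement "$g_n(w)=\theta$" about a node $w$ is a monadic formula of the tree. So there is $n^+$ such that the $n^+$-type of a tree determines $g_n$ of its root and the set of values of $g_n$ at its nodes.*

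**Proof.** (1) For each of the finitely many types outside $g_n(x)$ choose a tree with no thinning of that type, and take a common thinning. It follows that $g_n(x)$ is the set of restrictions of the members of $g_m(x)$.

(2) Common thinnings exist, so $t\in g_n(w)$ if and only if every thinning of the subtree at $w$ has a thinning of type $t$. This is monadic. ∎

**Definition 2.5.** A line is *$n$-uniform* if every value of $g_n$ that occurs in it occurs densely. Two lines are *$n$-similar* if the same values of $g_n$ occur in them.

**Definition 2.6.** The *span* of a node is the least closed interval containing it and its descendants. A tree is *nested* if, whenever $w$ lies on a fan and $w^+$ is the next point of that fan, the span of $w$ lies between $w$ (inclusive) and $w^+$ (exclusive). The *gap* of $w$ is then the open interval between this span and $w^+$.

A nested tree is *clean* if the spans along each infinite branch meet in a single blank point.

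Gaps are tame. Since fans are continuous, the span of the root of a clean tree is the disjoint union of nodes, gaps and blank points. The chain of nodes and gaps is σ-scattered, since those of bounded depth form a scattered set. Thinnings of clean trees are clean.

**Lemma 2.7.** *Every tree at $x$ has a clean thinning inside any given open interval around $x$. Its $n$-type can be any prescribed member of $g_n(x)$.*

**Proof.** Removing initial segments of fans, from the root down, makes the tree nested and puts it inside the interval. Enumerate each fan in type ω₁, so that every node other than the root has a *position*.

Nodes of the same depth have disjoint spans. So a marked point $z$ lies in all the spans of at most one infinite branch. Let $P_z$ be the set of positions on that branch, if it exists. By (H2), some club $E$ includes no infinite $P_z$.

Keep a child only if its position is in $E$ and exceeds the position of its parent, when the parent has one. Every surviving infinite branch has an infinite set of positions, included in $E$. The intersection of its spans is therefore a nonempty closed interval with no marked point, that is, a single blank point. Finally, thin once more to obtain the prescribed type. ∎

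In particular, germs do not change on passing to a tame subinterval. Such a subinterval of an $n$-uniform line is $n$-uniform and $n$-similar to it. As there are finitely many germs, every interval contains an $n$-uniform tame interval.

**Lemma 2.8.** *Given $\Sigma,r,\bar k$, there is $m$ with the following property. Let $(v,b)$ and $(v',b')$ be intervals of countable cofinality in lines $X$ and $X'$, with $g_m(v)=g_m(v')$. Let $Y$ be an $r$-lift of $X$. Suppose that, for all tame $I\subseteq(v,b)$ and $I'\subseteq(v',b')$, some $r$-lift of $I'$ has theory $Th_{\bar k}(Y{\restriction}I)$. Then some $r$-lift of $(v',b')$ has theory $Th_{\bar k}(Y{\restriction}(v,b))$.*

*The same holds with left and right interchanged.*

**Proof.** If $v$ has no right fan, both intervals are tame and there is nothing to prove. Otherwise choose clean trees $T,T'$ at $v,v'$, of the same $m$-type, whose spans end before $b,b'$.

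Colour each node in the right half of $T$ by its value under $Y$ and by the $\bar k$-theory of $Y$ on its gap. The chain of nodes and gaps is interpretable in the tree. So, by 1.2, a sufficiently high type of the coloured tree determines the theory of $Y$ on the right half of the span.

If $m$ is large, 1.3(1) copies the colouring to $T'$ with the same type. By hypothesis each gap in the right half of $T'$ has a lift with the theory assigned to it. What remains of the two intervals beyond the spans is tame, and the hypothesis applies there too. ∎

## 3. Preservation of germs under lifts

There are only ℵ₁ fans to consider in a line, and this lets us separate them.

**Lemma 3.1.** *Let $A_1,\dots,A_s$ be dense sets of marked points of a line. One can choose a fan on every uncountable side of every point, and disjoint dense sets $A_i'\subseteq A_i$, so that:*

1. *the chosen fans are pairwise disjoint and miss all the $A_i'$;*
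2. *there is no infinite sequence $x_0,x_1,\dots$ with each $x_i$ on a chosen fan of $x_{i+1}$.*

**Proof.** Enumerate the marked points in type at most ω₁, and choose their fans in this order. Two fans belonging to different points or different sides have countable intersection. So, after removing an initial segment, each new fan misses the earlier fans and the earlier points. This gives disjointness and (2).

Let $A_i^\circ$ consist of the points of $A_i$ on no fan, together with the isolated points of $A_i\cap F$ for every chosen fan $F$. Its closure includes $A_i$, so it is dense. It is nonstationary in every $F$. Shrink the fans to clubs missing all the $A_i^\circ$.

It remains to find disjoint dense subsets of the $A_i^\circ$. Take a maximal disjoint family of open intervals, each of which is either separable or has no separable subinterval. In the first case there is a countable base of subintervals, each meeting every $A_i^\circ$ in an infinite set. In the second case there are ℵ₁ subintervals with marked ends, each meeting every $A_i^\circ$ in ℵ₁ points. In both cases choose distinct points by recursion. ∎

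**Theorem 3.2.** *Given $\Sigma,r,n$, there is $p$ with the following property. If $X,X'$ are $p$-uniform, $p$-similar lines and $Y$ is an $n$-uniform $r$-lift of $X$, then $X'$ has an $n$-uniform $r$-lift that is $n$-similar to $Y$.*

**Proof.** Choose $p$ by 1.3(1) for $r$ and $n^+$. For each $n$-germ θ of a marked point of $Y$, fix such a point $x_\theta$. Let $A_\theta$ be the set of points of $X'$ whose $p$-germ is that of $x_\theta$ in $X$. Apply 3.1 to these dense sets. The chosen fans arrange the marked points of $X'$ in a forest. Every point has finite depth, and the points of the sets $A_\theta'$ are roots.

We colour by induction on depth. Suppose $x'$ is still uncoloured when its depth is reached. Then its descendants are uncoloured too. Choose $x\in X$ with the same $p$-germ, taking $x=x_\theta$ if $x'\in A'_\theta$. Some thinning $T'$ of the tree below $x'$ has the same $p$-type as some tree $T$ at $x$. Copy $Y{\restriction}T$ to $T'$, preserving the $n^+$-type.

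At the end every marked point is coloured, and its germ can be computed in the tree $T'$ with which it was coloured. By 2.4(2), only germs of $Y$ occur, and θ occurs at every point of $A_\theta'$. ∎

## 4. Shufflings

We now copy partitions into intervals. Fix Σ and $m$. Fix also a finite alphabet Δ in which each letter is either a *point letter*, naming one $m$-germ over Σ, or an *interval letter*, naming an ordered pair of such germs.

**Definition 4.1.** A *condensation* of a line $X$ is a line $W$ over Δ whose points are the classes of a partition of $X$ into singletons and compact intervals, in their natural order, such that:

- the blank points of $W$ are exactly the singletons of blank points;
- any other singleton $\{x\}$ has a point letter naming $g_m(x)$;
- a class $[x,y]$ with $x<y$ has an interval letter naming $(g_m(x),g_m(y))$.

Let $z$ be an end of a class $c$. The *outer* sides of $z$ are those not facing into $c$. A *part at $z$* is obtained from a tree at $c$ in $W$ by retaining, at the root, only the fans on the outer sides of $z$. A tree at $c$ is one part if $c$ is a singleton, and is two parts joined at the root otherwise.

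A branch of a tree in $W$ may enter a class at one end and leave it at the other, infinitely many times. The next definition describes such trees in terms of trees of $X$.

**Definition 4.2.** A *graft* is a Δ-labelled tree assembled from trees over Σ as follows.

Start with one tree and give its root a letter. If this is an interval letter, declare the root to be the left end or the right end, and discard its inner fan. Then label the remaining nodes from the top down. Consider a node $w$ on a left fan.

- If $w$ gets a point letter, or is blank and stays blank, continue with its children.
- If $w$ gets an interval letter, discard its descendants and *attach* to $w$ a new tree, with root $y$ say. The right fan of $y$, if there is one, becomes the right fan of $w$, and the labelling continues along it.

Right fans are treated symmetrically. The letters must name the correct $m$-germs, as computed in the original trees: that of $w$ for a point letter, those of $w$ and $y$ in their left-to-right order for an interval letter, and that of the root at the declared end.

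A graft is *placed* in a line if its constituent trees are clean trees of the line and the tree attached to $w$ lies in the gap of $w$. We then identify $w$ with the closed interval between $w$ and $y$. Spans, gaps and cleanness of a placed graft are defined as in 2.6, with these intervals as nodes. Its gaps are tame, and if it is clean its span is the union of nodes, gaps and blank points.

**Lemma 4.3.** *Given $n$, there is $p$ with the following property. Let $X,X'$ be $p$-uniform and $p$-similar, let $W$ be a condensation of $X$, and let $z$ be an end of a class. There is a part at $z$ such that every interval of $X'$ contains a clean placed graft with the same $n$-type and the same kind of root (singleton, left end or right end).*

**Proof.**

STEP 1: The choice of $p$. Consider disjoint unions $M$ of trees, equipped with an equivalence relation whose classes, called *blocks*, are unions of trees. A *selection* in $M^\sharp$ chooses one block among the immediate successors of each sequence. A graft *follows* the selection if its first tree lies in the block chosen for the empty sequence, and the tree attached at any node $s$ lies in the block chosen for $s$.

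For each $n$-type $t$ and each kind of root, the statement

> every selection is followed by a graft of type $t$ with this kind of root

is a monadic sentence about $M^\sharp$, by 2.4(2). By 1.4, choose $p\ge m$ so that $Tp_p(M)$ decides all these finitely many sentences.

STEP 2: The part. Let Θ be the union of the germs $g_p(x)$ for $x\in X$. If the classes on a left fan of $c$ in $W$ are replaced by their left ends, we get a left fan of the left end of $c$. The same holds on the right.

Choose a tree of $X$ at $z$ whose outer fans arise in this way, and continue in this way at the nodes that are singleton classes. Complete the tree arbitrarily elsewhere, and thin it so that its $p$-type is in Θ. Wherever one of the fans arising from $W$ meets a class with two ends, repeat the choice at the other end of that class. This presents a part at $z$ as a graft of trees with $p$-types in Θ. Let $t$ be its $n$-type.

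Let $M_0$ be the disjoint union of the trees used, together with infinitely many trees of each type in Θ. Let $M$ have infinitely many blocks, each a copy of $M_0$. The sentence for $t$ holds in $M^\sharp$, since every block contains all the trees that are needed.

STEP 3: A skeleton in $X'$. By 2.7, every interval of $X'$ contains a family of clean trees with disjoint spans, with infinitely many trees of each type in Θ and no others. Call such a family a block. It has the same $p$-type as $M_0$, by 1.3(2).

Put a block in the given interval. In each gap of each of its trees choose two disjoint closed intervals, *options* 0 and 1, and put a block inside each. Repeat through ω levels.

A marked point that lies in options of all levels determines one sequence in $2^\omega$. Since $\aleph_1<2^{\aleph_0}$, some $\rho\in2^\omega$ is determined by no marked point. At level $j$ keep only the options numbered $\rho(j)$. Every infinite decreasing sequence of surviving options now meets in a single blank point.

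STEP 4: The graft. Let $M'$ be the disjoint union of the surviving blocks, with further blocks added if there are only finitely many. By 1.3(2), $Tp_p(M')=Tp_p(M)$.

The skeleton gives a selection in $M'^\sharp$: choose the first block for the empty sequence, and for a node choose the surviving block in its gap. Extend this arbitrarily to the other sequences. Some graft of type $t$, with the required kind of root, follows the selection. It is placed in $X'$.

An infinite branch of this graft either stays eventually in one clean tree or passes through infinitely many options. In both cases its spans meet in a single blank point. ∎

**Theorem 4.4.** *Given $n$, there is $p$ with the following property. Let $X,X'$ be $p$-uniform and $p$-similar. Let $W$ be an $n$-uniform condensation of $X$ in which some class is not a singleton. Then $X'$ has an $n$-uniform condensation that is $n$-similar to $W$.*

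**Proof.** Apply 4.3 with $n^+$. Fix a class $c_0$ that is not a singleton. For each $n$-germ θ of a marked point of $W$, fix a class $c_\theta$ with that germ.

If $c_\theta$ is a singleton, an *item* for θ is a clean placed graft for it, as in 4.3. Otherwise an item consists of a graft for its left end followed by a graft for its right end, with the closed interval between the two roots regarded as one node. Items for θ exist in every interval.

We define *cells* by induction on their level. The only cell of level 0 is $X'$. Cut each cell into *slots* by a ℤ-sequence of blank points, and choose two disjoint closed options in each slot. Inside each option put, from left to right and with disjoint spans:

- a graft for the right end of $c_0$;
- an item for each θ;
- a graft for the left end of $c_0$.

The gaps of these grafts, and the intervals between consecutive entries of the list, are tame. They are the cells of the next level. As in Step 3 above, keep one option in each slot so that every infinite decreasing sequence of surviving options meets in a single blank point.

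Define the classes of $W'$ as follows. Take the nodes of the surviving grafts and items, except that the last root in each slot is joined to the first root in the next slot. The closed interval between these two roots becomes one class, with the letter of $c_0$. Every remaining point is the limit of a branch of a graft or lies in cells of all levels. It is therefore blank, and we make it a singleton class.

There is a whole slot between any two classes. Indeed, take the last cell containing both. Between them lies a cell of the next level, or an end segment of such a cell, and this contains slots. Hence $W'$ is dense. It is complete because the classes are closed intervals, and it is a condensation.

Every marked class of $W'$ is a node of a tree of $W'$ that has the same $n^+$-type as a tree of $W$; for roots made of two ends we use 1.3(3). So only germs of $W$ occur. Every slot contains each θ, and so each θ occurs densely. ∎

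**Lemma 4.5.** *Every $n$-uniform line is $n$-similar to an $n$-uniform line whose marked points form a σ-scattered chain.*

**Proof.** Perform the construction of 4.4 inside the given line, with two changes. The item for θ is an ordinary clean tree at a point of germ θ. The first and last entries in each option are single blank points.

Collapse each interval joining consecutive slots to a blank point. Its ends are blank, so the new point has countable cofinality on both sides. The result is a line whose marked points are the marked nodes of the items. Their germs are unchanged, and each θ occurs densely.

The nodes of depth at most $j$ in items of level at most $j$ form a scattered set. So the marked points form a σ-scattered chain. ∎

## 5. Decidability

**Theorem 5.1.** *Given Σ and $\bar k$, there is $p$ such that any two $p$-uniform, $p$-similar lines over Σ have the same $Th_{\bar k}$.*

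**Proof.** Induct on the length of $\bar k$, for all alphabets simultaneously. At length 0 the two lines have the same letters, and every pair of these letters occurs. We pass from $\bar k$ to $r^\frown\bar k$.

STEP 1: The constants. Choose $m$ by 2.8 for $\Sigma,r,\bar k$. Let Δ be the alphabet that records the following data about a class of a line $X$ with an $r$-lift $Y$:

- whether it is a singleton;
- the $m$-germs of its ends in $X$, and the values of $Y$ at its ends;
- $Th_{\bar k}$ of $Y$ on its interior, if it has one.

By 1.2 there is $\bar l$, of the same length as $\bar k$, such that $Th_{\bar l}$ of a word over Δ determines $Th_{\bar k}$ of the corresponding sum.

Choose $n$ large enough for the induction hypothesis for $(\Delta,\bar l)$ and for $(\Sigma\times r,\bar k)$, and for Lemma 2.8 with $\Delta,1,\bar l$. Choose $p\ge m$ large enough for 3.2 and 4.4 with this $n$.

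Let $X,X'$ be $p$-uniform and $p$-similar, and let $Y$ be an $r$-lift of $X$. Call a tame interval $I$ of $X$ *good* if every tame interval of $X'$ has an $r$-lift with theory $Th_{\bar k}(Y{\restriction}I)$. By symmetry it suffices to prove that $X$ itself is good.

STEP 2: Two closure properties.

(a) If a ℤ-sequence of blank points cuts $I$ into good intervals, then $I$ is good. To see this, cut the interval of $X'$ in the same way and use 1.2.

(b) If $(a,b)$ is tame, $a<v<b$, and all tame subintervals of $(a,v)$ and $(v,b)$ are good, then $(a,b)$ is good. To see this, choose $v'$ in the interval of $X'$ with $g_m(v')=g_m(v)$, colour it like $v$, and apply 2.8 on each side.

Let $x\sim y$ if all tame intervals between $x$ and $y$ are good. By (b), this is an equivalence relation with convex classes. By (a), the classes are closed. If there is only one class, (a) shows that $X$ is good.

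STEP 3: Suppose there are several classes. They form a dense complete chain. Choose a tame open interval $W$ of this chain. Leave the blank singletons blank and give the other classes their Δ-letters. Then $W$ is a condensation of a tame interval $J$ of $X$. Shrinking, we may assume that $W$ is $n$-uniform.

We shall show, possibly after one more shrinking, that all tame subintervals of $J$ are good. This is a contradiction, since $J$ contains inequivalent points.

STEP 4: Suppose all classes of $W$ are singletons. Shrink $J$ so that $Y{\restriction}J$ is $n$-uniform. Let $I\subseteq J$ and $I'\subseteq X'$ be tame. By 3.2, $I'$ has an $n$-uniform lift that is $n$-similar to $Y{\restriction}I$. By the induction hypothesis the two have the same $Th_{\bar k}$. So $I$ is good.

STEP 5: Suppose some class of $W$ is not a singleton. The interiors of such classes are then dense in $J$. By (a), it suffices to treat an interval $(a,b)$ whose ends are blank interior points of classes. If both ends are in the same class, it is good. So let
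$$a\in c=[x,y],\qquad b\in d=[u,w],\qquad c<d .$$

Let $(a',b')$ be a tame interval of $X'$. By 4.4 it has an $n$-uniform condensation $W'$ that is $n$-similar to $W$. Choose classes $c'=[x',y']<d'=[u',w']$ with the same $n$-germs as $c,d$.

By the induction hypothesis, all tame intervals of $W$ and $W'$ have the same $Th_{\bar l}$. Cut $(c,d)$ and $(c',d')$ at blank points and apply 2.8, with one colour, to both halves. This gives
$$Th_{\bar l}(W{\restriction}(c,d))=Th_{\bar l}(W'{\restriction}(c',d')).$$

Each marked class of $W'$ has the letter of some class of $W$, and it has a lift with the $\bar k$-theory recorded by that letter. This is clear for singletons. For intervals, the corresponding ends have equal $m$-germs and all tame subintervals of the class of $W$ are good. So we may cut both intervals at blank interior points and apply 2.8 twice.

By the choice of $\bar l$, these lifts together form a lift of $(y',u')$ with theory $Th_{\bar k}(Y{\restriction}(y,u))$. Finally, 2.8 gives lifts of $(a',y']$ and $[u',b')$ matching $Y$ on $(a,y]$ and $[u,b)$. Thus $(a,b)$ is good. ∎

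**Theorem 5.2.** *For every word $C$ of power at most ℵ₁ and every $\bar k$, some σ-scattered word of power at most ℵ₁ has the same $Th_{\bar k}$.*

**Proof.** Call a nonempty convex subset of $C$ *fine* if it satisfies the conclusion. A sum of σ-scattered chains along a σ-scattered index chain is σ-scattered. So, by 1.2, a convex set that is such a sum of fine sets is fine.

Let $x\approx y$ if all nonempty convex subsets of the closed interval between them are fine. This is a convex equivalence relation. Every nonempty convex subset of a class is a sum of fine sets along a reversed ordinal followed by an ordinal, and so is fine. In particular, two classes cannot be adjacent.

Suppose there is more than one class. The classes form a dense chain $D$. Label each class by its $\bar k$-theory and take the Dedekind completion of $D$. Give a new letter ∗ to the added points having an uncountable side, and leave the other added points blank. By 2.1, every tame interval of this completion is a line. Choose such an interval $J$ that is $p$-uniform, for $p$ sufficiently large.

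Let $I\subseteq J$ be tame. By 4.5 and 5.1, the word of $I$ is equivalent, to any degree fixed in advance, to a σ-scattered word of power at most ℵ₁. Delete the letter ∗, and replace every other letter by a σ-scattered word of power at most ℵ₁ having the theory it names. By 1.2, the union of the classes in $I$ is fine.

Take clean trees at the two ends of an arbitrary bounded interval of $J$. They present it as a sum of tame intervals and marked points along a σ-scattered chain of power at most ℵ₁, apart from blank points. So the union of its classes is fine too. Adding pieces of classes at the two ends, we find that any two classes in $J$ are equivalent, a contradiction.

Hence there is only one class, and $C$ is fine. ∎

Theorems 5.2 and 1.5 give **Theorem A**. Only (H1) and (H2) were used.

## 6. The forcing

**Context.** $V\models$ GCH.

Fix a graph Γ on the vertex set $\{5,6,\dots\}$ in which $(\mathbb N,+,\cdot)$ is interpretable without parameters (see [Ho], §5.5). Let $\mathcal S$ consist of the sets
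$$\{0,i,3,n\}\qquad\text{and}\qquad\{0,i,4,n,n'\},$$
where $i\in\{1,2\}$ and the vertices $n,n'$ are equal or adjacent. Let $\langle S_\alpha:\alpha<\omega_2\rangle$ list each member of $\mathcal S$ exactly ℵ₂ times.

**Definition 6.1.** For $B\subseteq\omega_2$, a condition $p\in P_B$ consists of the following.

1. A countable ordinal $\delta_p$ and a countable tree $T_p\subseteq\mathbb Z^{\le\delta_p}$, closed under initial segments. Every node shorter than $\delta_p$ has all its immediate successors in $T_p$, and has an extension in $T_p$ of length $\delta_p$.
2. A labelling $\lambda_p:T_p\to\omega$ with $\lambda_p(t^\frown z)=|z|$.
3. A countable $u_p\subseteq B$ and, for each $\alpha\in u_p$, a node $t_\alpha$ of length $\delta_p$ and a closed set $c_\alpha\subseteq\delta_p+1$, such that $\lambda_p(t_\alpha{\restriction}\gamma)\in S_\alpha$ for all $\gamma\in c_\alpha$.

A stronger condition end-extends the labelled tree, enlarges $u_p$, extends each $t_\alpha$, and adds to each $c_\alpha$ only ordinals above $\delta_p$. Let $P=P_{\omega_2}$.

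The forcing is σ-closed. At the limit δ of a decreasing sequence with increasing heights, put on the top level the unions of the $t_\alpha$, and enough further branches to cover the tree. Label them 0, and add δ to every $c_\alpha$. A Δ-system argument, using CH, gives the ℵ₂-chain condition. Each $P_B$ is a complete suborder of $P$, since the remaining $t_\alpha$ can always be prolonged without adding to their $c_\alpha$.

Let $G$ be generic for $P$. It gives a labelled tree $(T,\lambda)$ with countable levels, and distinct cofinal branches $b_\alpha$, $\alpha<\omega_2$. For every $S\in\mathcal S$, every node lies on ℵ₂ branches $b_\alpha$ with $S_\alpha=S$. Write $D_n=\lambda^{-1}(n)$.

Let $H$ be generic over $V[G]$ for adding ℵ₂ Cohen reals. Our model is $V[G][H]$. Cardinals are preserved, and $2^{\aleph_0}=\aleph_2$.

**Lemma 6.2.** *In $V[G][H]$ the $b_\alpha$ are the only cofinal branches of $T$. The set $D_n$ is stationary along $b_\alpha$ if and only if $n\in S_\alpha$.*

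**Proof.** Cohen forcing adds no cofinal branches and preserves stationary sets, so we work in $V[G]$.

Suppose a condition forces $\dot b$ to be a cofinal branch different from all the $b_\alpha$. Build a decreasing ω-sequence below it, with heights converging to some δ, that decides $\dot b{\restriction}\delta$. By bookkeeping, arrange that $\dot b$ splits below δ from every $t_\alpha$ that appears, and that every node lies on some $t_\alpha$. At the limit put only the $t_\alpha$ on the top level. Then $\dot b{\restriction}\delta$ is not in the tree, a contradiction.

If $n\notin S_\alpha$, the generic club $c_\alpha$ shows that $D_n$ is nonstationary along $b_\alpha$. Let $n\in S_\alpha$, and let a name for a club be given. Build a decreasing sequence forcing its limit height δ into the club and separating $t_\alpha$ from all the other $t_\beta$. At the limit, give $t_\alpha$ the label $n$. ∎

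**Definition 6.3.** In $V[G][H]$, a node $t$ *decides* $X\subseteq T$, with *value* $v\subseteq\omega$, if all but at most ℵ₁ of the α with $t\in b_\alpha$ satisfy

(†) for every $n\in S_\alpha$: $X\cap D_n$ is stationary along $b_\alpha$ if and only if $n\in v$.

The value is unique and passes to extensions of $t$. By 6.2, every $v\subseteq\omega$ is the value of $\lambda^{-1}(v)$ at every node.

**Theorem 6.4.** *For every $X\subseteq T$ in $V[G][H]$ there is $A\subseteq\omega_2$, of power at most ℵ₁, with the following property. For each $\alpha\notin A$, some node of $b_\alpha$ decides $X$, and its value satisfies (†) for this α.*

**Proof.**

STEP 1: Take a nice Cohen name $\dot X\in V[G]$. By the chain condition, it belongs to $V[G\cap P_A]$ for some $A$ of power at most ℵ₁. For a Cohen condition $h$ put
$$X_n^h=\{t\in D_n:h\not\Vdash t\notin\dot X\}.$$
Every club of $V[G][H]$ contains a club of $V[G]$. Hence $X\cap D_n$ is nonstationary along $b_\alpha$ if and only if, for some $h\in H$, the set $X_n^h$ is nonstationary along $b_\alpha$ in $V[G]$.

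STEP 2: For $\alpha\notin A$ let $V_\alpha=V[G\cap P_{\omega_2\setminus\{\alpha\}}]$. The coordinate α is generic over $V_\alpha$ for the pairs $(t,c)$ as in 6.1(3), with $t\in T$. No countable sequences of ordinals are added. So this forcing is equivalent to forcing with $T$ and then shooting a club, by closed bounded conditions, through
$$E_\alpha=\{\gamma:\lambda(b_\alpha{\restriction}\gamma)\in S_\alpha\}.$$
The second step preserves the stationarity of subsets of $E_\alpha$ [BHK].

For $Y\subseteq T$ in $V[G\cap P_A]$, say that $t$ *kills* $Y$ if, in $V_\alpha$, the condition $t\in T$ forces $Y$ to be nonstationary along the generic branch. If $Y\subseteq D_n$ and $n\in S_\alpha$, then $Y$ is nonstationary along $b_\alpha$ in $V[G]$ exactly when some node of $b_\alpha$ kills $Y$.

STEP 3: Killing does not depend on $\alpha\notin A$. Suppose $p\in P_{\omega_2\setminus\{\alpha\}}$ forces that $t$ kills $Y$, where $Y$ has a $P_A$-name. Let $q$ extend $p{\restriction}A$ in this forcing. Permute the indices outside $A\cup\{\alpha\}$, preserving the sets $S_\beta$, so as to move $u_p\setminus A$ off $u_q$. The image of $p$ forces the same statement and is compatible with $q$. Hence $p{\restriction}A$ already forces it.

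For $\beta\notin A$, there is a bijection from $\omega_2\setminus\{\alpha\}$ to $\omega_2\setminus\{\beta\}$ that fixes $A$ and preserves the list of sets. It transfers the statement to $V_\beta$.

STEP 4: Let $K_n$ be the set of nodes that kill $X_n^h$ for some $h\in H$. It is closed under extension. For $\alpha\notin A$ and $n\in S_\alpha$, Steps 1–3 show that $X\cap D_n$ is nonstationary along $b_\alpha$ if and only if $b_\alpha$ meets $K_n$.

The set $K_n$ belongs to $V_\alpha[H]$, and $b_\alpha$ is $T$-generic over this model by the product lemma. So, for each $n$, the branch contains a node that is in $K_n$ or has no extension in $K_n$. Choose $t\in b_\alpha$ above these countably many nodes. It decides $X$ with value $\{n:t\notin K_n\}$, and (†) holds for α. ∎

In particular, every node has an extension deciding any given finite list of sets.

## 7. The reduction

We work in $V[G][H]$. Order $T$ lexicographically, with each node preceding its extensions. This is a chain of power ℵ₁. The *cone* of a node is the set of its extensions. Every cone contains a nonempty open interval, and every nonempty open interval contains a cone.

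**Lemma 7.1.** *The initial segments of $T$ of uncountable cofinality are exactly the segments $L_\alpha$ in which the branches $b_\alpha$ are cofinal. A set meets every closed cofinal subset of $L_\alpha$ if and only if it is stationary along $b_\alpha$.*

**Proof.** A node of limit length is the lexicographic supremum of its proper initial segments. So $b_\alpha$ is a closed cofinal subset of $L_\alpha$ of type ω₁. This gives the second assertion.

Conversely, take an increasing ω₁-sequence in $T$. The levels are countable, so for each γ its restrictions to length γ are eventually defined and constant. These restrictions form a cofinal branch determining the same initial segment. Apply 6.2. ∎

Thus stationarity along the branches is monadically expressible. Let $D=\bigcup_{n\ge5}D_n$.

**Definition 7.2.** For $e\in\{3,4\}$ and a nonempty interval $I=(a,b)$, let $\tau_e(I,X,X')$ be the following monadic formula, with parameters $D_0,\dots,D_4,D$:

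> For every $Y\subseteq D_0$ there is an initial segment $L$ of uncountable cofinality, containing $a$ and not $b$, in which $D_e$, $X\cap D$ and $X'\cap D$ are stationary, and in which either both $D_1$ and $Y$ are stationary, or both $D_2$ and $D_0\setminus Y$ are stationary.

The quantifier over $Y$ serves to ignore any ℵ₁ exceptional branches.

Let $\mathfrak B$ be the structure whose elements are all sets of vertices of Γ, with two relations. $R_3(v,v')$ says that $v$ and $v'$ meet. $R_4(v,v')$ says that some vertex of $v$ is equal or adjacent to some vertex of $v'$. From now on we retain only the vertices in the value of a set.

**Lemma 7.3.** *$\tau_e(I,X,X')$ holds if and only if some node whose cone lies in $I$ decides $X$ and $X'$ with values related by $R_e$.*

**Proof.** Let $t$ be such a node, with vertices $n,n'$ witnessing $R_e$. Given $Y$, extend $t$ to decide $Y$ and $D_0\setminus Y$. One of these two sets is stationary along all but at most ℵ₁ of the branches through the extension. Put $i=1$ if it is $Y$, and $i=2$ otherwise. There are ℵ₂ branches through the extension with $S_\alpha=\{0,i,e,n,n'\}$. For all but at most ℵ₁ of them, $L_\alpha$ is as required.

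Conversely, suppose there is no such node. Let $A$ be a set of power at most ℵ₁ satisfying 6.4 for both $X$ and $X'$. Enumerate $A$ in type at most ω₁, and recursively choose pairwise disjoint final segments of the branches $b_\alpha$, $\alpha\in A$. Let $Y$ be the intersection of $D_0$ with the union of the chosen segments for which $2\in S_\alpha$.

Suppose $L_\alpha$ is a witness for this $Y$. If $\alpha\in A$ and $1\in S_\alpha$, then both $Y$ and $D_2$ are nonstationary along $b_\alpha$. If $\alpha\in A$ and $2\in S_\alpha$, then both $D_0\setminus Y$ and $D_1$ are nonstationary along it. Hence $\alpha\notin A$.

By 6.2, $e\in S_\alpha$, and there are vertices $n,n'\in S_\alpha$ such that $X\cap D_n$ and $X'\cap D_{n'}$ are stationary along $b_\alpha$. A sufficiently long node of $b_\alpha$ has its cone in $I$ and decides both sets. By (†), the values contain $n$ and $n'$ respectively. They are therefore related by $R_e$, a contradiction. ∎

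**Definition 7.4.** In any chain with six distinguished subsets, define forcing for first-order formulas in $R_3,R_4$ without equality. Conditions are nonempty open intervals $(a,b)$, and variables range over subsets of the chain.

- $I\Vdash R_e(X,X')$ if $\tau_e(I',X,X')$ holds for every condition $I'\subseteq I$.
- $I\Vdash\neg\varphi$ if no condition $I'\subseteq I$ forces φ.
- $I\Vdash\varphi\wedge\psi$ if $I$ forces both.
- $I\Vdash\forall X\,\varphi(X)$ if $I\Vdash\varphi(X)$ for every $X$.

For each φ, forcing is expressed by a monadic formula computable from φ. The formula $\tau_e$ is preserved when $I$ is enlarged, so the conditions forcing an atomic formula form a regular open set. We therefore have a Boolean-valued structure. In every chain, and for every choice of the six parameters, each logically valid sentence is forced by all conditions.

**Lemma 7.5.** *In $T$, with the parameters above, $I\Vdash\varphi(\bar X)$ if and only if φ holds in $\mathfrak B$ of the values of $\bar X$ at every node that decides $\bar X$ and has its cone in $I$.*

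**Proof.** Induct on φ. The atomic case follows from 7.3, because deciding nodes are dense, values pass to extensions, and every cone contains an interval. The same three facts handle negation, and conjunction is immediate. For the universal quantifier, use also that every element $v$ of $\mathfrak B$ is the value of $\lambda^{-1}(v)$ at every node. ∎

**Proof of Theorem B.** In $\mathfrak B$, the singletons are the $v$ satisfying
$$R_3(v,v)\ \wedge\ \forall w\,\forall w'\,\big(R_3(v,w)\wedge R_3(v,w')\to R_3(w,w')\big).$$
On singletons, $R_3$ is equality and $R_4\wedge\neg R_3$ is adjacency. So Γ, and hence arithmetic, is interpretable in $\mathfrak B$ without using equality.

Consequently there are a sentence ψ true in $\mathfrak B$ and a computable translation $\varphi\mapsto\varphi^\circ$ of arithmetical sentences, all without equality, with two properties:

- if Robinson's arithmetic Q proves φ, then $\psi\to\varphi^\circ$ is logically valid;
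- $\mathfrak B\models\varphi^\circ$ if and only if φ is true.

Here ψ asserts the translated axioms of Q, together with the finitely many statements saying that the interpretation is well defined.

Let $\varphi^*$ be the monadic sentence saying that, for all choices of the six parameters, every condition forces $\psi\to\varphi^\circ$. If Q proves φ, then $\varphi^*$ holds in every chain. If Q refutes φ, then $\varphi^*$ fails in the chain $T$, by 7.5.

The theorems of Q and the sentences refutable in Q are recursively inseparable. Since $T$ has power ℵ₁, the monadic theory of the chains of power at most ℵ₁ is undecidable in $V[G][H]$. ∎
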